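# Nonlocality without Entanglement Is Highly Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a list of orthogonal product states of two parties, the local distinguishability problem asks whether the parties can identify an unknown member of the list by local operations and classical communication. We show that this problem is undecidable, and we find its exact degree in each of its three standard readings. It is RE-complete for finitely many rounds, coRE-complete when an arbitrarily small error is tolerated, and $\Sigma^1_1$-complete for a single protocol with unboundedly many rounds. The lower bounds hold in fixed dimension. In the last reading, the distinguishable lists do not even form a Borel set.

## 1 Introduction

Given pairwise orthogonal product vectors $\psi_1,\dots,\psi_N$ in $\mathbb C^{d_A}\otimes\mathbb C^{d_B}$, the local distinguishability problem is to decide whether Alice and Bob, each holding one half of an unknown $\psi_i$, can find $i$ by local operations and classical communication (LOCC). For $|00\rangle,|01\rangle,|1{+}\rangle,|1{-}\rangle$ they can: Alice measures, and tells Bob which basis to use. For the domino states of Bennett et al. [3] they cannot, even approximately. This phenomenon is called *nonlocality without entanglement*. Many examples and partial criteria have been found since 1999, but no general way to recognise it.

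The question has three readings [6]. One may ask for a protocol with finitely many rounds, for one protocol whose error tends to zero as it runs, or for a sequence of protocols whose errors tend to zero.

**Main technical contributions.** We settle all three readings, as shown in Table 1. Each lower bound holds with the dimensions and the number of states fixed. These constants are large, and we do not try to reduce them.

*Table 1: Local distinguishability of bipartite orthogonal product states.*

| Reading | Complexity | Proved in |
|---|---|---|
| finitely many rounds | RE-complete | Thms. 7, 20 |
| one protocol, unboundedly many rounds | $\Sigma^1_1$-complete, not Borel | Thms. 7, 21 |
| arbitrarily small error | coRE-complete | Thms. 7, 20 |

The method comes from the undecidability proof of Bordais, Busatto-Gaston, Guha and Raskin [4] for global window PCTL. They store counter values as exponentially small probabilities, pass them between gadgets by equations that must hold after every history, and check them in side branches. A strict inequality then lets a strategy choose an arbitrarily large but finite counter value, which raises coRE-hardness to $\Sigma^1_1$-hardness.

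In our setting, the constraint that holds after every history is that the states remain orthogonal. Three obstacles have to be overcome.

1. The parties may use any quantum measurement. A frame of dominoes confines them to a chosen polytope of diagonal operators, and releases them at chosen exits (Proposition 10).
2. Orthogonality of two product states only says that one of two local quantities vanishes. It cannot directly equate a number held by Alice with one held by Bob. We check such equations digit by digit (Proposition 11).
3. Orthogonality is a closed condition, so strict inequalities are not available. We build a gadget that can be crossed with any positive step size, but not with step size zero (Proposition 17).

**Related work.** Two orthogonal pure states are always locally distinguishable [20], and unextendible product bases never are in finitely many rounds [9]. For complete product bases, Kleinmann, Kampermann and Bruß [14] show that the three readings agree. Both they and Fu, Leung and Mančinska [10] ask whether unlimited resources ever help in perfect discrimination. Corollary 22 shows that they do, even for product states.

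Lower bounds on the number of rounds appear in [21], and the corresponding classes of operations are separated in [6, 8]. Recent work treats six bipartite product states [22], graph-theoretic criteria [12], and an algorithm for multiqubit product bases [24]. Undecidability is known for abstract resource theories [18], and high undecidability for PCTL satisfiability [7].

Our plans are the bi-martingales of Aumann and Hart [1]. Mirror points generalise the four-point configuration found in [1, 19], and Lemma 8 is the known locality principle for functional hulls [13, 15]. Dominoes along the border of a grid also appear in [23]. The small steps in our positivity gadget recall the protocol for AND in [5].

Basu, Khorasgani, Maji and Nguyen [2] state semi-algebraicity and decidability results for certain lamination hulls of finite sets. Our $K^{\rm fin}$ is a lamination hull, and our results are incompatible with any form of their theorem that covers two factors of arbitrary dimension. Remark 12 gives a short counterexample to that form.

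## 2 Preliminaries

A *family* $\Psi$ is a finite list of non-zero, pairwise orthogonal product vectors. We do not normalise them. In decision problems their entries have rational real and imaginary parts. Hardness refers to many-one reductions. All trees are rooted and have at most countably many children per node.

**Definition 1.** A *protocol* is a tree whose nodes carry pairs $(A,B)$ of non-zero positive semidefinite matrices. The root carries $(I,I)$. The children of an inner node $(A,B)$ either carry pairs $(A_k,B)$ with $\sum_kA_k=A$, or pairs $(A,B_k)$ with $\sum_kB_k=B$.

This is the usual description of LOCC. A node records the outcomes announced so far. If $M\otimes M'$ is the accumulated Kraus operator, then $A=M^*M$ and $B=M'^*M'$. Conversely, a splitting $\sum_k A_k=A$ is carried out by the Kraus operators $A_k^{1/2}A^{-1/2}$ on the support of $A$. An input $\psi$ has then become $(A^{1/2}\otimes B^{1/2})\psi$ at the node $(A,B)$.

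**Discrimination problems.** Put $p_i=\langle\psi_i|A\otimes B|\psi_i\rangle$ and $\operatorname{err}(A,B)=\sum_ip_i-\max_ip_i$. Let $\operatorname{err}_n$ be the sum of $\operatorname{err}$ over the leaves of the protocol truncated at depth $n$. Up to a constant factor, this is the error probability of the best guess after $n$ rounds, for the prior proportional to $\|\psi_i\|^2$.

**Definition 2.** A family is

- *finitely distinguishable* if some finite protocol has $\operatorname{err}=0$ at all leaves;
- *$\omega$-distinguishable* if some protocol has $\operatorname{err}_n\to0$;
- *asymptotically distinguishable* if the infimum of $\operatorname{err}_n$ over all protocols and all $n$ is $0$.

Each notion implies the next. They correspond to the classes $\mathrm{LOCC}_{\mathbb N}$, $\mathrm{LOCC}$ and $\overline{\mathrm{LOCC}}$ of [6]. With boundedly many rounds, finitely many outcomes per round suffice [6, Theorem 2]. Our lower bound for $\omega$-distinguishability also holds if protocols must terminate almost surely.

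**Example 3.** Consider the eight domino states
$$(|0\rangle\pm|1\rangle)|0\rangle,\quad(|1\rangle\pm|2\rangle)|2\rangle,\quad|2\rangle(|0\rangle\pm|1\rangle),\quad|0\rangle(|1\rangle\pm|2\rangle).$$
If they remain orthogonal at a node $(A,I)$, then $A$ is diagonal in both bases $\{|0\rangle\pm|1\rangle,|2\rangle\}$ and $\{|0\rangle,|1\rangle\pm|2\rangle\}$, so it is scalar. The same holds for Bob. Hence no perfect protocol can start.

**Plans and hulls.** A *position* is a point $(u,v)$ in a product of two finite-dimensional real affine spaces. Alice holds $u$ and Bob holds $v$. A function is *bi-convex* (resp. *bi-affine*) if it is convex (resp. affine) in each of $u$ and $v$. A *product map* applies an affine map to each of $u$ and $v$.

A *plan* from $z$ is a tree labelled by a bounded set of positions, with $z$ at the root. Each inner node has a probability distribution of full support on its children. Its label is the mean of their labels, and one of its two coordinates is shared by all of them. Alice *moves* at a node if some child has a different $u$, and likewise for Bob. A random descent, which stays put at leaves, is a bounded martingale $Z_n$ with an almost sure limit $Z_\infty$.

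**Definition 4.** Let $K$ be a compact set of positions, called a *target*. Then $z$ belongs to

- $K^{\rm fin}$ if some finite plan from $z$ has all its leaves in $K$;
- $K^{\rm as}$ if some plan from $z$ almost surely reaches a leaf in $K$;
- $K^{\rm lim}$ if some plan from $z$ has $Z_\infty\in K$ almost surely;
- $K^{\rm env}$ if $f(z)\le0$ for every continuous bi-convex $f$ on the whole space with $f\le0$ on $K$.

**Lemma 5.**

(a) $K^{\rm fin}\subseteq K^{\rm as}\subseteq K^{\rm lim}\subseteq K^{\rm env}$. If a plan has $Z_\infty\in K$ almost surely, all its labels lie in $K^{\rm env}$.

(b) $K^{\rm env}$ is a compact subset of $\operatorname{conv}K$. It contains the segment between any two of its points that share a coordinate.

(c) For each $z\in K^{\rm env}$, there is a finitely supported probability measure on $K$ under which every bi-affine $g$ has mean $g(z)$. In particular, bi-affine equations valid on $K$ are valid on $K^{\rm env}$.

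*Proof.* For continuous bi-convex $f$, Jensen's inequality gives $f(z)\le\mathbb Ef(Z_\infty)$. This applies to the subplan at any node, which proves (a). Part (b) follows from the definition. If (c) failed, a hyperplane would separate the image of $z$ under $(u,v)\mapsto(u,v,u\otimes v)$ from the convex hull of the image of $K$. This would give a bi-affine function that is positive at $z$ and non-positive on $K$. ∎

We use optional stopping in the following form. Start at a node and stop at some later node, or take the limit if the stop never comes. The stopped position has the starting label as its mean. If it equals the starting label almost surely, then nobody moves at the starting node.

**Mirrors and blocks.** If $z$ and $z'$ share a coordinate, the *mirror* of the step from $z$ to $z'$ is $2z-z'$. A plan *takes* this step by splitting $z$ equally between $z'$ and the mirror.

We often divide a player's coordinates into *blocks*. A block $p$ consists of a real *mass* $\mu_p$ and a vector, its *content*. The *pure* vector $[p,x]$ has mass $1$ and content $x$ in block $p$, and is zero elsewhere. Suppose a bi-affine map $\phi_{pq}$ is given for each block $p$ of Alice and $q$ of Bob. Then a unique bilinear map sends each $([p,x],[q,y])$ to $\phi_{pq}(x,y)$. We call it the *bilinear extension*, and take unspecified $\phi_{pq}$ to be zero.

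## 3 Distinguishability for orthogonal product states

In this section we express distinguishability as membership in a hull. We then show, conversely, that a large class of hull problems can be expressed by families.

**Hull characterisation.** Fix positive definite matrices $W_A,W_B$ of trace one. Let $\mathcal S$ be the compact convex set of positive semidefinite pairs with $\operatorname{tr}(W_AA)=\operatorname{tr}(W_BB)=1$. Let $\mathcal T$ be the zero set of $\operatorname{err}$ in $\mathcal S$.

**Proposition 6.** A family is finitely distinguishable iff $(I,I)\in\mathcal T^{\rm fin}$, and $\omega$-distinguishable iff $(I,I)\in\mathcal T^{\rm lim}$. If it is asymptotically distinguishable, then $(I,I)\in\mathcal T^{\rm env}$. Every $(A,B)\in\mathcal T^{\rm env}$ lies in $\mathcal S$ and satisfies
$$\langle\psi_i|A\otimes B|\psi_j\rangle=0\qquad(i\ne j).\tag{1}$$

*Proof.* Give the node $(A,B)$ the probability $\operatorname{tr}(W_AA)\operatorname{tr}(W_BB)$ and normalise both matrices. This turns a protocol into a plan from $(I,I)$ inside $\mathcal S$, with $\operatorname{err}_n=\mathbb E\operatorname{err}(Z_n)$. Every such plan arises in this way. The two equivalences follow.

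Let $f$ be continuous and bi-convex with $f\le0$ on $\mathcal T$, and let $\epsilon>0$. By compactness, $f\le\epsilon+C\operatorname{err}$ on $\mathcal S$ for some $C$. Hence $f(I,I)\le\epsilon+C\operatorname{err}_n$ for every protocol, which gives the third claim.

On $\mathcal T$ at most one $p_i$ is non-zero, so (1) holds by the Cauchy–Schwarz inequality. Lemma 5 gives the last claim. ∎

**Theorem 7.** Finite distinguishability is in RE, $\omega$-distinguishability is in $\Sigma^1_1$, and asymptotic distinguishability is in coRE.

This theorem and the next two lemmas are proved in Appendix A.

**Lemma 8 (Locality).** Let $g$ be continuous and bi-convex. Let $C$ be a closed and relatively open subset of $K^{\rm env}\cap\{g\ge0\}$ that is disjoint from $K$. Then $g=0$ on $C$.

**Lemma 9 (Transfer).** Let $K'$ and $K$ be targets. Let $M$ be a product of affine subspaces in the space of $K'$, and let $\pi$ be a product map from $M$ to the space of $K$. Suppose that every $z\in(K')^{\rm env}\cap M$ with $\pi(z)\notin K$ lies outside $K'$, and has a neighbourhood in which $(K')^{\rm env}$ is contained in $M$. Then
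$$\pi\big((K')^{\bullet}\cap M\big)\subseteq K^\bullet\qquad\text{for }\bullet\in\{{\rm fin},{\rm lim},{\rm env}\}.$$

**Finite targets.** The next result contains the quantum part of the reduction.

**Proposition 10.** From a finite non-empty rational target $K$ and a rational cube $\Omega$ of positions, one can compute families $\Psi(z)$ for $z\in\Omega$. They have a common size and common dimensions, their local vectors are rational affine functions of $z$, and the following hold.

(i) If $z\in K^{\rm fin}$ (resp. $K^{\rm as}$), a finite (resp. almost surely terminating) protocol distinguishes $\Psi(z)$ without error.

(ii) If $\Psi(z)$ is finitely, $\omega$- or asymptotically distinguishable, then $z$ lies in $K^{\rm fin}$, $K^{\rm lim}$ or $K^{\rm env}$, respectively.

*Proof.* *Step 1: two polytopes.* Write $K=\{(x_k,y_k)\}_k$. Choose rational cubes $X,Y$ with $K\cup\Omega$ in the interior of $X\times Y$. Give Alice new coordinates $\lambda_k$, and Bob new coordinates $\nu_{k,\sigma}$ for $\sigma=\pm1$. Writing $\mathbf e$ for unit vectors, put
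$$P=\operatorname{conv}\big(X\times\{0\}\cup\{(x_k,\pm\mathbf e_k)\}_k\big),\qquad Q=\operatorname{conv}\big(Y\times\{0\}\cup\{(y_k,\pm\mathbf e_{k,\sigma})\}_{k,\sigma}\big).$$
For $z=(x,y)\in\Omega$, the points $u^0=(x,0)$ and $v^0=(y,0)$ are interior to $P$ and $Q$. Let $\bar\nu=\sum\nu_{k,\sigma}$, so that $|\bar\nu|\le1$ on $Q$. An *exit* is a point of $P\times Q$ with $\bar\nu=\pm1$ that satisfies
$$(\lambda_k-\sigma)\,\nu_{k,\sigma}=0\qquad\text{for all }k,\sigma.\tag{2}$$

The exits are exactly the points $((x_k,\sigma\mathbf e_k),(y_k,\pm\mathbf e_{k,\sigma}))$. Indeed, at an exit some $\nu_{k,\sigma}$ is non-zero. Then $\lambda_k=\sigma$, which determines Alice's point. By (2), all other coordinates of $\nu$ vanish. So $\nu_{k,\sigma}=\pm1$, which determines Bob's point.

Compute non-zero rational affine functions with $P=\{f_i\ge0\text{ for all }i\}$ and $Q=\{g_j\ge0\text{ for all }j\}$. By adding redundant inequalities and rescaling, we arrange that

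- $f_1$ and $f_2$ are positive constants;
- $g_1$ and $g_2$ are positive multiples of $1+\bar\nu$ and $1-\bar\nu$;
- $\sum_if_i=\sum_jg_j=1$ (scale everything down and add one more function on each side).

All $f_i(u^0)$ and $g_j(v^0)$ are positive. Since $P$ and $Q$ are bounded, the $f_i$ and the $g_j$ span the respective spaces of affine functions.

Form a list $(\ell^t,m^t)_{1\le t\le T}$ of pairs of non-zero rational vectors as follows. For each equation (2), include coefficients that express its two factors in the $f_i$ and the $g_j$. Include $(\ell,\mathbf 1)$ for each $\ell$ in a basis of the relations $\sum\ell_if_i=0$, where $\mathbf 1$ is the all-ones vector. Likewise include $(\mathbf 1,m)$ for a basis of the relations among the $g_j$.

A probability vector that respects the relations among the $f_i$ equals $f(u)=(f_i(u))_i$ for some $u\in P$. Hence probability vectors $a,b$ satisfy $(\ell^t\cdot a)(m^t\cdot b)=0$ for all $t$ iff $(a,b)=(f(u),g(v))$ for a point of $P\times Q$ satisfying (2).

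*Step 2: the states.* Alice's Hilbert space has an orthonormal basis consisting of the vectors $|i,l\rangle$ with $1\le l\le2T+1$, and two *keys* $\kappa_1=|1,0\rangle$ and $\kappa_2=|2,2T+2\rangle$. We call $i$ the *column* and $l$ the *level*. Group the levels in two ways:
$$\mathcal G_1:\ \{0,1\},\{2,3\},\dots,\{2T,2T+1\},\{2T+2\};\qquad\mathcal G_2:\ \{0\},\{1,2\},\dots,\{2T+1,2T+2\}.$$

For $c=1,2$, replace $|i,l\rangle$ and $|i,l+1\rangle$ by $|i,l\rangle\pm|i,l+1\rangle$ whenever both exist and $\{l,l+1\}\in\mathcal G_c$. The resulting orthogonal basis contains $\kappa_{3-c}$. Let $\mathcal A_c$ be the rest of it, which is a basis of $\kappa_{3-c}^\perp$. Define Bob's space, his keys $\kappa'_c$ and his sets $\mathcal B_c$ in the same way, with columns $j$.

The family $\Psi(z)$ consists of the *frame*
$$\mathcal A_1\otimes\kappa'_1,\qquad\mathcal A_2\otimes\kappa'_2,\qquad\kappa_2\otimes\mathcal B_1,\qquad\kappa_1\otimes\mathcal B_2$$
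and, for each $t$, the two states
$$\chi_t=\sum_i|i,2t\rangle\otimes\sum_j|j,2t\rangle,\qquad\chi'_t=\sum_i\ell^t_if_i(u^0)|i,2t\rangle\otimes\sum_jm^t_jg_j(v^0)|j,2t\rangle.$$

Let $A(u)$ act on column $i$ as the scalar $f_i(u)/f_i(u^0)$, and define $B(v)$ similarly. These maps are affine and injective, with $A(u^0)=I$ and $B(v^0)=I$. Moreover,
$$\langle\chi_t|A(u)\otimes B(v)|\chi'_t\rangle=(\ell^t\cdot f(u))\,(m^t\cdot g(v)).\tag{3}$$
As $(u^0,v^0)$ satisfies (2), we get $\chi_t\perp\chi'_t$. The frame is orthogonal because $\mathcal A_c\perp\kappa_{3-c}$ and $\mathcal B_c\perp\kappa'_{3-c}$. All remaining pairs have disjoint supports. Thus $\Psi(z)$ is a family.

Choose $W_A$ diagonal and positive definite, with entries in column $i$ summing to $f_i(u^0)$. Choose $W_B$ similarly. Then $\operatorname{tr}(W_AA(u))=\operatorname{tr}(W_BB(v))=1$.

*Step 3: proof of (i).* Follow the given plan with $\lambda=\nu=0$. At a leaf $(x_k,y_k)$, Alice sets $\lambda=\sigma\mathbf e_k$ for a fair random sign $\sigma$. Bob then sets $\nu=\pm\mathbf e_{k,\sigma}$ with equal probabilities. The image of this plan under $(u,v)\mapsto(A(u),B(v))$ defines a protocol. If the plan terminates almost surely, so does the protocol on every input, because $W_A\otimes W_B$ has full rank.

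It remains to finish from an exit. There $g_c(v)=0$ for some $c\in\{1,2\}$. Put $d=3-c$. The operator $A(u)^{1/2}\otimes B(v)^{1/2}$ rescales each frame state and annihilates $\mathcal A_c\otimes\kappa'_c$. Alice now measures which group of $\mathcal G_d$ contains her level. This disturbs no surviving state. Each group contains exactly one even level, so there are three cases.

- The group is the level of $\kappa_c$. Only states of $\kappa_c\otimes\mathcal B_d$ remain, and Bob identifies them.
- The group contains the level of $\kappa_d$. The remaining states are in $\mathcal A_d\otimes\kappa'_d$ or $\kappa_d\otimes\mathcal B_c$. Bob tests whether he holds $\kappa'_d$. If so, Alice identifies the state, and otherwise he does.
- The group contains $2t$ with $1\le t\le T$. Bob tests for $\kappa'_d$ as before. If the answer is negative, only the images of $\chi_t$ and $\chi_t'$ remain. They are product vectors, orthogonal by (3), so one party can tell them apart.

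*Step 4: proof of (ii).* Let $(A,B)\in\mathcal T^{\rm env}$ have positive diagonal entries at all four keys. Apply (1) within $\mathcal A_c\otimes\kappa'_c$. Apply it also between that set and $\kappa_{3-c}\otimes\mathcal B_c$, whose span contains $\kappa_{3-c}\otimes\kappa'_c$. This shows that $A$ is diagonal in the basis $\mathcal A_c\cup\{\kappa_{3-c}\}$, for both values of $c$.

Non-orthogonal eigenvectors of $A$ have the same eigenvalue, and the vectors of the two bases overlap all along each column. So $A$ is scalar on each column, and the same argument applies to $B$. Write the scalars as $a_i/f_i(u^0)$ and $b_j/g_j(v^0)$. Then $a$ and $b$ are probability vectors. By (1) for $\chi_t,\chi'_t$ and the end of Step 1, the pair $(A,B)$ has the form $(A(u),B(v))$.

Let $M$ be the set of all pairs $(A(u),B(v))$, with $u,v$ unrestricted, and let $\pi$ read off $(x,y)$. A point of $\mathcal T^{\rm env}\cap M$ has $(u,v)\in P\times Q$, and satisfies (2) by (1) and (3). If its image is not in $K$, it is not an exit, so its four key entries are positive. Then both states $(|1,0\rangle\pm|1,1\rangle)\otimes\kappa_1'$ survive, and the point is outside $\mathcal T$. By the preceding argument, all nearby points of $\mathcal T^{\rm env}$ lie in $M$. Proposition 6 and Lemma 9 now give (ii). ∎

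**Targets defined by equations.** An *equational target* has the form
$$K=\Big\{(x,y)\in\bigcup_kE_k\times E'_k:\ \Phi(x,y)=0\Big\}.$$
Here the $E_k,E'_k$ are finitely many non-empty rational polytopes, and $\Phi$ is a vector-valued bi-affine map with rational coefficients. A point is *dyadic* if its coordinates lie in $\mathbb Z[1/2]$.

**Proposition 11.** From an equational target $K$, one can compute a finite non-empty rational target $K'$ and a rational product map $\iota$ with the following properties.

(i) If $z\in K^{\rm as}$, then $\iota(z)\in(K')^{\rm as}$. If a finite plan from $z$ ends in dyadic points of $K$, then $\iota(z)\in(K')^{\rm fin}$.

(ii) If $\iota(z)\in(K')^\bullet$, then $z\in K^\bullet$, for $\bullet\in\{{\rm fin},{\rm lim},{\rm env}\}$.

*Proof.* *Digits.* After clearing denominators, write $\Phi(x,y)=\phi(x)+\phi'(y)+\beta(x,y)$ with integer coefficients, where $\phi,\phi'$ are affine and $\beta$ is bilinear. Put $\hat x=(x,\phi(x))$ and $\hat y=(y,\phi'(y))$. For $\xi=(x,s)$ and $\eta=(y,s')$, let
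$$\Theta(\xi,\eta)=s+s'+\beta(x,y),$$
so that $\Theta(\hat x,\hat y)=\Phi(x,y)$. For a triple $\delta=(d,d',c)$ of integer vectors, define
$$S_\delta\xi=\big(4x-d,\ 16s+4\beta(x,d')-c\big),\qquad S'_\delta\eta=\big(4y-d',\ 16s'+\beta(d,4y-d')+c\big).$$
Expanding gives $\Theta(S_\delta\xi,S'_\delta\eta)=16\,\Theta(\xi,\eta)$.

The *digit* of $(\xi,\eta)$ is the unique $\delta$ for which the new $x$, $y$ and $s$ have all entries in $[0,1)$. If $\Theta=0$, the new $s'$ is then bounded in terms of $\beta$ alone. We can therefore compute rational cubes $D,D'$ and a finite set $\Delta$ with the following property. Starting from $(\hat x,\hat y)$ with $(x,y)\in K$ and repeatedly applying the current digit, we stay in $D\times D'$ and use only digits in $\Delta$.

From a dyadic point of $K$, this iteration reaches $(0,0)$. First $x$ and $y$ become zero. Then $s$ does, and with it $s'=-s$.

*The target.* Alice has blocks $\mathsf{in}$, $\star$ and $\delta\in\Delta$, and extra coordinates $\lambda_k$. Bob has a block $\mathsf{in}$ and, for each $k$ and $\sigma=\pm1$, a separate copy of the blocks $\star$ and $\delta\in\Delta$.

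Fix $(k,\sigma)$, set $\lambda=\sigma\mathbf e_k$, and use Bob's copy $(k,\sigma)$. For all $(x,y)\in E_k\times E'_k$, consider the two steps
$$([\mathsf{in},x],[\mathsf{in},y])\to([\mathsf{in},x],[\star,\hat y])\to([\star,\hat x],[\star,\hat y]).$$
For all $(\xi,\eta)\in D\times D'$ and $\delta\in\Delta$, consider the four steps
$$([\star,\xi],[\star,\eta])\to([\star,\xi],[\delta,\eta])\to([\delta,\xi],[\delta,\eta])\to([\delta,\xi],[\star,S'_\delta\eta])\to([\star,S_\delta\xi],[\star,S'_\delta\eta]).$$

Let $R_{k,\sigma}$ consist of the mirrors of these steps and the point $([\star,0],[\star,0])$. No equation links Alice's parameter to Bob's, so $R_{k,\sigma}$ is a finite union of products of polytopes. Let $K'$ be the set of vertices of all these products, over all $(k,\sigma)$. Every point of $R_{k,\sigma}$ reaches $K'$ in two moves. Let $\iota(x,y)$ be $([\mathsf{in},x],[\mathsf{in},y])$ with $\lambda=0$.

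*Proof of (i).* Follow the image of the given plan. At a leaf in $E_k\times E'_k$, Alice sets $\lambda=\pm\mathbf e_k$ with equal probabilities. The players then take the steps above, always using the current digit, and stop if they reach $([\star,0],[\star,0])$. Each step ends in a mirror with probability $1/2$, so the plan terminates almost surely. From a dyadic leaf it is finite.

*Proof of (ii).* Let $M$ be the set of positions where both players are pure in block $\mathsf{in}$, with $\lambda$ arbitrary. Let $\pi$ read off the contents $(x,y)$. We check the hypothesis of Lemma 9 at a point $z\in(K')^{\rm env}\cap M$.

Suppose first that $\lambda_k=\sigma$ for some $(k,\sigma)$. The measure of Lemma 5(c) is then carried by $R_{k,\sigma}$. On that set, Alice's block $\mathsf{in}$ is a non-negative multiple of $(1,x')$ for some $x'\in E_k$. Averaging gives $x\in E_k$, and similarly $y\in E'_k$.

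Let $\Gamma$ be the bilinear extension of the following maps, using Bob's copy $(k,\sigma)$.

| $(\mathsf{in},\mathsf{in})$ | $(\mathsf{in},\star)$ | $(\star,\star)$ | $(\star,\delta)$ | $(\delta,\delta)$ | $(\delta,\star)$ |
|---|---|---|---|---|---|
| $\Phi(x,y)$ | $2\Theta(\hat x,\eta)$ | $4\Theta(\xi,\eta)$ | $8\Theta(\xi,\eta)$ | $16\Theta(\xi,\eta)$ | $2\Theta(S_\delta\xi,\eta)$ |

The value of $\Gamma$ doubles along every step, so it vanishes at every mirror. It also vanishes at $([\star,0],[\star,0])$. Hence $\Phi(x,y)=\Gamma(z)=0$, and $\pi(z)\in K$.

Suppose now that $\lambda_k\ne\pm1$ for all $k$. Then $z\notin K'$. The following bi-affine identities hold on $K'$, hence on $(K')^{\rm env}$.

- Each player has total mass $1$.
- The product of $\lambda_k-\sigma$ with any coordinate of Bob's copy $(k,\sigma)$ is zero.
- The product of Bob's mass in $\mathsf{in}$ with any coordinate of Alice's blocks $\star$ and $\delta$ is zero.

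Near $z$, they force first Bob and then Alice to be pure in $\mathsf{in}$. So Lemma 9 applies. ∎

**Remark 12.** Let $K$ be the diagonal of $[0,1]\times[0,1]$. Then $\iota^{-1}((K')^{\rm fin})$ lies in the diagonal and contains its dyadic points. It is also countable. Indeed, by induction, the roots of finite plans with a given shape, given movers and given leaves form a product set, and a product set inside the diagonal has at most one point. So $(K')^{\rm fin}$ is not semi-algebraic, although $K'$ is finite.

## 4 Undecidability

By Section 3, it is enough to encode computations in an equational target. As in [4], counter values will be stored as negative powers: the value $c$ becomes $2^{-c}$. It is convenient to treat a slightly more general model.

**Definition 13.** A *program* has registers $x\in[0,1]^n$ and finitely many locations. One location is initial. A different one is accepting and has no outgoing transition. There are finitely many transitions between locations, of two kinds.

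- An *update* has a non-empty rational polytope $G\subseteq[0,1]^n$ as its guard. It applies an invertible rational affine map $F$ with $F(G)\subseteq[0,1]^n$.
- A *guess* of register $j$ has the guard $x_j=1$. It replaces $x_j$ by any number in $(0,1]$.

A run is *good* if it is infinite or ends in the accepting location.

**Gadgets.** We build a directed bipartite graph whose vertices are blocks. Locations belong to Alice. Bob has a source vertex $o$, with one edge to the initial location $q_0$. Each transition from $q$ to $q'$ becomes a path
$$q\to t_1\to t_2\to t_3\to t_4\to t_5\to q'$$
through fresh vertices, of which Bob owns $t_1,t_3,t_5$ and Alice owns $t_2,t_4$. All these are *main* vertices, with contents in $\mathbb R^n$. Each vertex $p$ has a polytope $L_p$ of *legal* contents. It is the guard for $t_1$, and $[0,1]^n$ for the other main vertices.

Each edge carries equations between the content $x$ at its tail and the content $y$ at its head. They are $x=y$, except on $t_1\to t_2$. There, an update has $y=F(x)$, and a guess has $x_j=1$ and $x_i=y_i$ for $i\ne j$.

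In a guess, $t_3$ is called a *check vertex* and has a side path $t_3\to t_A\to t_B$. Alice owns $t_A$ and Bob owns $t_B$. Their contents consist of $n$ registers and three more entries, named $a_1,a_2,a_3$ and $b_1,b_2,b_3$ respectively. Both have legal set $[0,8]^{n+3}$. Both side edges equate the registers. If $y$ is the content of $t_3$, the edge $t_3\to t_A$ also carries
$$a_1=y_j,\qquad a_2=a_1y_j,\qquad a_3=a_2y_j.\tag{4}$$
The edge $t_A\to t_B$ also carries
$$2a_2-5a_1b_1+2b_2=0,\qquad2a_3-5a_2b_1+2a_1b_2=0,\qquad2a_2b_1-5a_1b_2+2b_3=0.\tag{5}$$

The map $\Phi$ has one component for each edge equation, namely its bilinear extension. It also has, for each non-adjacent pair of an Alice block and a Bob block, all products of a coordinate of one with a coordinate of the other.

A position is *admissible* if $\Phi=0$ and each player has total mass $1$. The underlying undirected graph has no cycle of length at most $4$. So at an admissible position at least one player is pure.

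A *configuration* is a pure vector. We write $c\to c'$, and speak of predecessors and successors, if the blocks are joined by an edge whose equations hold. We write $\langle c,w\rangle$ for the position where the owner of $c$ holds $c$ and the other player holds $w$. The target $K$ consists of the admissible positions of the following forms.

- **(T1)** $\langle c,\,2c^--c^+\rangle$, where $c^-,c,c^+$ are legal configurations on a directed path of length two whose middle vertex is not a check vertex.
- **(T2)** $\langle c,\,3c^--c^+-c^A\rangle$, where $c^-,c,c^+,c^A$ are legal configurations in the blocks $t_2,t_3,t_4,t_A$ of a guess.
- **(T3)** $\langle c,c'\rangle$, where both configurations are legal and $c'$ is in the accepting location.
- **(T4)** The players are pure in $t_A$ and $t_B$, all entries lie in $[-64,64]$, and $a_1=-1$, or $b_1=-1$, or $a_1,b_1\ge1$.

This is an equational target. By Lemma 5(c), all points of $K^{\rm env}$ are admissible. For $x\in[0,1]^n$, the initial position is $z(x)=([q_0,x],[o,x])$.

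**Proposition 14 (Simulation of runs).** If a good run starts from $x$, then $z(x)\in K^{\rm as}$. If it is accepting, has no guess and has dyadic register values, then a finite plan from $z(x)$ ends in dyadic points of $K$.

*Proof.* The run gives a path $c_0\to c_1\to\cdots$ of legal main configurations with $c_0=[o,x]$. The plan takes the step from $\langle c_i,c_{i-1}\rangle$ to $\langle c_i,c_{i+1}\rangle$, whose mirror has the form (T1). An accepting run ends in (T3).

At a check vertex, with $c_i=[t_3,y]$, put $r=y_j\in(0,1]$ and $\gamma(s)=(s,s^2,s^3)$. Alice splits equally between $c_{i+1}$, the configuration $[t_A,(y,\gamma(r))]$, and a point of the form (T2). In the second branch, Bob takes the step to $[t_B,(y,\gamma(2r))]$, whose mirror has the form (T1).

At $a=\gamma(s)$ and $b=\gamma(s')$, the left sides of (5) equal $(s-2s')(2s-s')$ times $1$, $s$ and $s'$. So (5) holds when one parameter is twice the other.

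Suppose that one player holds $\gamma(s)$ with $0<s<1$, and the other holds $\gamma(2s)$. The whole line through $\gamma(s)$ and $\gamma(4s)$ is then admissible for the first player. That player splits $\gamma(s)$ between $\gamma(4s)$ and the point $\gamma(s)-(1+s)(1,5s,21s^2)$ of this line. The latter has first entry $-1$ and gives a position of the form (T4). In the other branch, the smaller parameter has doubled. Since $r>0$, after finitely many moves both parameters lie in $[1,4]$, which is again of the form (T4).

All side branches are therefore finite. The main branch is left with probability at least $1/2$ at each step. ∎

For the converse, fix a plan with $Z_\infty\in K$ almost surely. All its labels are admissible. We say that a node *enters* $c$ if its label is $\langle c,c^-\rangle$ with $c^-\to c$, and the holder of $c^-$ moves there.

**Lemma 15.** A player who is pure in a main block can move only if the other player is pure.

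*Proof.* Let the player hold $[q,y]$, and let the other have at least two non-zero blocks. Their only common neighbour is $q$, so the player must stay in block $q$. It remains to see that $y$ is determined.

Some block of the other player has non-zero mass. Unless $q$ is the vertex $t_2$ of a guess, the edge to that block determines $y$. In the exceptional case, both $t_1$ and $t_3$ are non-zero. The content of $t_3$ is its mass times $y$, so this mass is non-zero, and $y$ is again determined. ∎

**Proposition 16 (Step gadget specification).** Suppose that a node enters a main configuration $c$ whose vertex is neither the accepting location nor adjacent to it. Then $c$ is legal, and a proper descendant enters a successor of $c$. At a check vertex, both successors are entered by proper descendants.

*Proof.* By symmetry, let Bob hold $c$ and Alice hold $c^-$. Descend until the first node at which Bob moves. Let $U$ be Alice's vector there, or her limit vector if Bob never moves. Then $\mathbb EU=c^-$.

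If Bob moves, Lemma 15 shows that $U$ is a predecessor or a successor of $c$. In the latter case, that node enters $U$. If Bob never moves, $\langle c,U\rangle$ almost surely has the form (T1) or (T2), with $c$ in the middle.

For each out-neighbour $p$ of the vertex of $c$, the mass $\mu_p(U)$ has mean $0$. It equals $1$ at a successor in $p$, equals $-1$ at a target point that uses $p$, and is $0$ otherwise.

Suppose that target points have probability $0$. Then so do successors, and $U$ is almost surely a predecessor. Each block contains at most one predecessor of $c$, so $\mathbb EU=c^-$ forces $U=c^-$ almost surely. This contradicts the assumption that Alice moves.

So target points have positive probability, and $c$ is legal. Each block $p$ that they use with positive probability contains a successor that is entered. Points of the form (T2) use both out-neighbours. ∎

**Proposition 17 (Positivity gadget specification).** In a guess of register $j$, no node enters $c=[t_A,(y,0,0,0)]$ with $y_j=0$.

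*Proof.* Consider the positions where Alice holds $[t_A,(y,a,0,0)]$ and Bob holds
$$(1-\mu)[t_3,y]+\mu[t_B,(y,0,0,0)]+b\,\mathbf e,$$
where $\mathbf e$ is the unit vector of the coordinate $b_1$. Let $N$ be the closed set of those with $a=0$ or $(\mu,b)=(1,0)$. A node entering $c$ has $(a,\mu,b)=(0,0,0)$. We list the admissible moves from $N$.

- If $a=0$, the register equations and (5) allow Bob to change only $\mu$ and $b$.
- If $a\ne0$, the register equations and the first equation of (4) force Bob's block $t_3$ to be zero. Equations (5) give $b_2=0$, and then $b_1=b_3=0$. So Bob cannot move.
- If $\mu\ne1$ and $(\mu,b)\ne(0,0)$, both of Bob's blocks are non-zero. Alice must stay in $t_A$, and the edge from $t_3$ determines her content.
- If $\mu=1$, Alice must stay in $t_A$ with registers $y$. For $b\ne0$, equations (5) give $a_2=0$, and then $a_1=a_3=0$. For $b=0$, they give $a_2=a_3=0$, so she can change only $a$.

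Thus the plan can leave $N$ only through a move of Alice at $(0,0,0)$. Start from a node entering $c$, and stop at the first node with such a move. Almost surely, the stopped position is $(0,0,0)$ or lies in $K\cap N$.

A point of $K\cap N$ has either the form (T1), with $a=0$, $\mu=-1$ and $b\le0$, or the form (T4), with $\mu=1$ and $a+b=-1$. The stopped value of $a+b$ is therefore non-positive. Its mean is $0$, so (T4) has probability $0$. The stopped value of $\mu$ is then non-positive with mean $0$, so (T1) has probability $0$. Hence the stopped position is almost surely the starting one, although Bob moves at the starting node. This is a contradiction. ∎

Asymptotic distinguishability does not provide a single plan, so it needs a separate statement. The proof is in Appendix B.

**Proposition 18 (Robust step gadget specification).** Suppose that the program has no guess. Let $c^-\to c$ with $\langle c,c^-\rangle\in K^{\rm env}$, where $c$ is not in the accepting location. Then $c$ has a legal successor $c^+$ with $\langle c^+,c\rangle\in K^{\rm env}$.

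**Combining the gadgets.**

**Proposition 19.** From a program, one can compute families $\Psi_x$ for $x\in[0,1]^n$. They have a common size and common dimensions, their local vectors are rational affine functions of $x$, and the following hold.

(a) $\Psi_x$ is $\omega$-distinguishable iff a good run starts from $x$. In that case, an almost surely terminating protocol distinguishes it.

(b) If the program has no guess, $\Psi_x$ is asymptotically distinguishable iff a good run starts from $x$.

(c) If $\Psi_x$ is finitely distinguishable, an accepting run starts from $x$. The converse holds for runs with dyadic values and no guess.

*Proof.* Apply Proposition 11 to $K$. Then apply Proposition 10 to $K'$, with a cube containing all points $\iota(z(x))$. Put $\Psi_x=\Psi(\iota(z(x)))$. Proposition 14 gives all the implications from runs to protocols.

Let $\Psi_x$ be $\omega$-distinguishable, so that $z(x)\in K^{\rm lim}$. As $z(x)\notin K$, somebody moves at a node labelled $z(x)$. Bob's vector $[o,x]$ determines Alice's, so the mover is Bob, and the node enters $[q_0,x]$.

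Repeated use of Proposition 16 gives a path of main configurations. It is infinite, or it reaches a vertex $t_5$ that leads to the accepting location. All guards on this path hold, and all guessed values lie in $[0,1]$. At each check vertex the successor in $t_A$ is entered too, so the guessed value is positive by (4) and Proposition 17. The path is therefore a good run. If the plan is finite, the chain of proper descendants must end, and the run is accepting. This proves (a) and (c).

For (b), we have $z(x)\in K^{\rm env}$, and repeated use of Proposition 18 gives a good run. ∎

A counter machine becomes a program as follows. An increment halves $x_j$. A decrement has the guard $x_j\le1/2$ and doubles $x_j$. A zero test has the guard $x_j=1$. We use Minsky's theorem [16]: there is a deterministic counter machine for which halting, as a function of the initial value of the first counter, is RE-complete.

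**Theorem 20.** For families of orthogonal product states, finite distinguishability is RE-complete and asymptotic distinguishability is coRE-complete. Each lower bound holds for a fixed number of states in fixed dimensions.

*Proof.* The upper bounds are in Theorem 7. Translate Minsky's machine, and start from $x=(2^{-m},1,\dots,1)$. The program follows the computation on input $m$, with dyadic values.

If the halting location is accepting, Proposition 19(c) shows that $\Psi_x$ is finitely distinguishable iff the machine halts. If it is instead a non-accepting location without transitions, Proposition 19(b) shows that $\Psi_x$ is asymptotically distinguishable iff the machine runs forever. ∎

For the last result we use two classical facts. First, there is a decidable predicate $R$ such that the set of $m$ satisfying
$$\exists f\in\mathbb N^{\mathbb N}\ \forall l\ \ R(m,f(0),\dots,f(l))$$
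is $\Sigma^1_1$-complete [17, Chapter 16]. Second, the trees on $\mathbb N$ that have an infinite branch do not form a Borel set [11, Section 27].

**Theorem 21.** For families of orthogonal product states, $\omega$-distinguishability is $\Sigma^1_1$-complete, already for a fixed number of states in fixed dimensions. Moreover, for some $N,d_A,d_B$, the $\omega$-distinguishable families are not a Borel subset of $(\mathbb C^{d_A}\otimes\mathbb C^{d_B})^N$.

*Proof.* The upper bound is in Theorem 7. Consider a counter machine that can load an arbitrary natural number into an empty counter. On input $m$, it chooses $f(0),f(1),\dots$ in this way. After each choice it evaluates $R$, and it blocks if the answer is negative. It never accepts. It has an infinite run iff $m$ lies in the complete set above.

Translate the machine, using a guess for each choice. Runs of the machine give runs of the program. Conversely, in a run of the program all registers stay positive. The values $\lfloor-\log_2x_j\rfloor$ then form a run of the machine, because halving adds one, the guard $x_j\le1/2$ implies a positive value, and the guard $x_j=1$ implies the value zero. Proposition 19(a) gives the lower bound.

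For the second claim, code a tree on $\mathbb N$ by a bit sequence $(s_i)_{i\ge1}$, and add a register initialised to $\theta=\sum_i3s_i4^{-i}$. The program reads the next bit with two updates: $\theta\mapsto4\theta$ with guard $\theta\le1/4$, and $\theta\mapsto4\theta-3$ with guard $\theta\ge3/4$. It stores the bits read so far in a counter, and tests membership in the tree in place of $R$.

The resulting family depends continuously on the tree. It is $\omega$-distinguishable iff the tree has an infinite branch. So the set of $\omega$-distinguishable families is not Borel. ∎

The three problems are nested and have different degrees, so both inclusions between them are strict.

**Corollary 22.** Some family of orthogonal product states is $\omega$-distinguishable but not finitely distinguishable. Some other such family is asymptotically distinguishable but not $\omega$-distinguishable.

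## Appendix

### A Proofs of Section 3

*Proof of Theorem 7.* For a fixed finite tree, the existence of an error-free protocol is a first-order sentence over the reals, which is decidable by Tarski's theorem. Enumerating trees gives membership in RE.

A general protocol is coded by a subtree of $\mathbb N^{<\omega}$ and a sequence of reals. Definition 1 and the condition $\operatorname{err}_n\to0$ are arithmetical in this code. This gives membership in $\Sigma^1_1$.

For coRE, take $W_A$ and $W_B$ scalar, and put $z_0=(I,I)$. We claim that a family fails to be asymptotically distinguishable iff some rational polynomial $p$ is bi-convex on $\mathcal S$, satisfies $p\le\operatorname{err}$ on $\mathcal S$, and has $p(z_0)>0$. For a given $p$ these conditions are decidable, so the claim suffices. If $p$ exists, Jensen's inequality gives $\operatorname{err}_n\ge p(z_0)$ for all protocols.

Conversely, let $h(z)$ be the infimum of $\mathbb E\operatorname{err}(Z_\infty)$ over plans of bounded depth from $z$ inside $\mathcal S$, and suppose that $h(z_0)>0$. Then $h$ is bi-convex and $0\le h\le\operatorname{err}$. Being bounded and bi-convex, it is locally Lipschitz on the relative interior of $\mathcal S$, which contains $z_0$.

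For small $\epsilon>0$, the function $h(z_0+(1-\epsilon)(z-z_0))$ is continuous and bi-convex on a neighbourhood of $\mathcal S$. It equals $h(z_0)$ at $z_0$, and is at most $\operatorname{err}+h(z_0)/4$ on $\mathcal S$. Convolve it with a narrow smooth probability density, and add a small multiple of $\|z\|^2$. This changes it arbitrarily little on $\mathcal S$, and makes both partial Hessians positive definite there. Approximate the result in the $C^2$ norm on $\mathcal S$ by a rational polynomial, and subtract a rational constant close to $h(z_0)/2$. This gives $p$. ∎

*Proof of Lemma 8.* Put $H=K^{\rm env}$. The compact sets $C$ and $K\cup((H\cap\{g\ge0\})\setminus C)$ are disjoint. Choose a bounded open set $O\supseteq C$ whose closure misses the second set. The compact set $\partial O\cap\{g\ge0\}$ is then disjoint from $H$.

Take the maximum of $0$ and finitely many functions that separate its points from $K$, and scale it up. This gives a continuous bi-convex $h\ge0$ that vanishes on $K$ and satisfies $h>g$ on $\partial O$.

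Let $f=\max(g,h)$ on $O$, and $f=h$ elsewhere. Near $\partial O$ we have $f=h$. So $f$ is continuous and locally bi-convex, hence bi-convex. It vanishes on $K$, so $f\le0$ on $H$. Thus $g\le0$ on $C$. ∎

*Proof of Lemma 9.* Put $H=(K')^{\rm env}$. Take a plan from a point of $M$ with $Z_\infty\in K'$ almost surely. Cut each branch at its first node in $\pi^{-1}(K)$.

By induction, all remaining nodes lie in $M$. Indeed, let $z\in M$ be a node with $\pi(z)\notin K$. The segment from $z$ to any child lies in $H$ by Lemma 5. Its initial part lies in the affine space $M$, so the child does too.

On a branch that is not cut, the limit almost surely lies in $K'\cap M$, which $\pi$ maps into $K$ by hypothesis. The image of the cut plan under $\pi$ proves the cases fin and lim.

Now let $z\in H\cap M$ and suppose that $\pi(z)\notin K^{\rm env}$. Choose a continuous bi-convex $f$ that is negative on $K$ and positive at $\pi(z)$. Extend $\pi$ to a product map on the whole space, and put $g=f\circ\pi$. By hypothesis, the closed set $C=H\cap M\cap\{g\ge0\}$ misses $K'$ and is relatively open in $H\cap\{g\ge0\}$. Lemma 8 gives $g(z)=0$, a contradiction. ∎

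### B Complements of Section 4

*Proof of Proposition 18.* Put $H=K^{\rm env}$. By symmetry, let Bob hold $c=[q,y^*]$, and let $c^-$ lie in block $p^-$. As there is no guess, the equations between $q$ and each neighbour $p$ read $y=F_p(x)$ for an affine bijection $F_p$. Let $J$ be the set of out-neighbours $p$ with $F_p^{-1}(y^*)\in L_p$.

Suppose that the conclusion fails. Since $H$ and the sets $L_p$ are closed, there is $\epsilon>0$ such that, whenever $\|y-y^*\|\le\epsilon$,

- $([p,F_p^{-1}(y)],[q,y])\notin H$ for $p\in J$;
- $F_p^{-1}(y)\notin L_p$ for out-neighbours $p\notin J$.

Put $w_{p^-}=1$, $w_p=2$ for $p\in J$, and $w_p=0$ for the other neighbours of $q$. Let $g$ be the bilinear extension of
$$([p,x],[q,y])\mapsto w_p\big(1-\epsilon^{-2}\,(F_p(x)-y^*)\cdot(y-y^*)\big).$$

Let $D$ be the closed set of points of $H$ where Bob is pure in $q$ or Alice is pure in $p^-$. On $D$, let $y$ denote Bob's content in the first case, and the image of Alice's content under $F_{p^-}$ in the second. The two definitions agree where both apply, so $y$ is continuous. The edge equations give
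$$g=G\cdot\big(1-\epsilon^{-2}\|y-y^*\|^2\big)\ \text{ on }D,\qquad\text{where }G=\mu_q\sum_pw_p\mu_p.$$

Let $C$ be the closed set of points of $D$ with $\|y-y^*\|\le\epsilon$ and $g\ge1/2$. On $C$ we have $G>0$ and $\|y-y^*\|<\epsilon$. If Bob is pure at a point of $C$, he is in $q$, since $G>0$. If Alice is pure there, she is in $p^-$, since $G>0$ and the choice of $\epsilon$ excludes $J$.

*The set $C$ is relatively open in $H\cap\{g\ge1/2\}$.* At every point of $H$ some player is pure, and being pure in a given block is a closed condition. So every point of $H$ near a point of $C$ lies in $D$. It also has $\|y-y^*\|<\epsilon$, by continuity.

*The set $C$ misses $K$.* A point of the form (T3) in $C$ would use the blocks $p^-$ and $q$, and neither is accepting. A point of the form (T1) with Alice pure in $p^-$ has $\mu_q\le0$, so $G\le0$. Finally, take a point of the form (T1) with Bob pure in $q$ and $\|y-y^*\|\le\epsilon$. Its successor is legal, so lies in a block of $J$, and $G\le2-2=0$.

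Lemma 8, applied to $g-1/2$, shows that $g=1/2$ on $C$. But $\langle c,c^-\rangle$ lies in $C$ and has $g=1$. This is a contradiction. ∎
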